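\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Proof}{\noindent\textit{Proof.}\hspace{2mm}}
\newcommand{\Remark}{\noindent\textit{Remark.}\hspace{2mm}}
\newcommand{\qeda}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ov}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cp}{\operatorname{Cap}}
\date{}
\begin{document}

\begin{center}
{\bf\Large THE RANGE OF THE DIMENSION OF HARMONIC MEASURE\\[3mm]
AND THE ENDPOINT OF BOURGAIN'S THEOREM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
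\end{center}

\begin{abstract}
Let $d_n$ be the supremum of the dimensions of harmonic measures in $\R^n$. We prove that for $n\ge3$ the harmonic measure of every domain is carried by a set of zero $d_n$-dimensional Hausdorff measure. For $n\geq 2$ we determine, in terms of $d_n$, all the possible pairs formed by the dimension of a boundary and the dimension of its harmonic measure. Each pair is realized by a Cantor set with exact dimensional harmonic measure, and is approximated by self-similar ones. In particular $d_n$ is itself an exact dimension, and the maximal dimension drop equals $2$.
\end{abstract}

\noindent{\it\footnotesize 2020 Mathematics Subject Classification}. {\scriptsize 31B15; 28A78; 28A80; 60J45}.\\
{\it\footnotesize Key words}. {\scriptsize Harmonic measure; Hausdorff dimension; Bourgain's constant; capacity; Cantor sets.}

\tableofcontents

\section{Introduction}

Let $\Omega$ be a domain of $\R^n$, $n\ge2$, with non-polar boundary. Let $\omega$ be its harmonic measure, that is, the distribution of the point at which Brownian motion started from a fixed pole leaves $\Omega$. We write $\dim$ for Hausdorff dimension and $\ov\dim\,\omega$ for the least dimension of a Borel set which carries $\omega$, and we put
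\begin{equation}\label{dn}
d_n=\sup_{\Omega\subset\R^n}\ov\dim\,\omega .
\end{equation}
The number $n-d_n$ is {\it Bourgain's constant}. The lower and upper {\it local dimensions} of $\omega$ at $x$ are the lower and upper limits of $\log\omega(B(x,t))/\log t$ as $t\to0$. We say that $\omega$ has {\it exact dimension} $d$ if both equal $d$ at $\omega$-almost every point. In that case $\ov\dim\,\omega=d$.

\smallskip
In the plane, Makarov \cite{Ma1} proved that harmonic measure has dimension $1$ in simply connected domains, and Jones and Wolff \cite{JW} proved that $d_2=1$. Wolff \cite{W1} then reached the endpoint: every planar harmonic measure is carried by a set of $\sigma$-finite length. For $n\ge3$, Bourgain \cite{Bo} proved that $d_n<n$ and Wolff \cite{W2} that $d_n>n-1$ (see also \cite{LVV}). The value of $d_n$ is unknown, and we refer to Albert, Badger and Genschaw \cite{ABG} for explicit estimates.

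We deal with two questions which can be answered without knowing this value. The first one is whether Bourgain's theorem holds at its endpoint. The definition \eqref{dn} only provides a carrier which is null for the Hausdorff measures $\mathcal H^d$ with $d>d_n$. We prove the following.

\smallskip
\noindent{\it 1- If $n\ge3$, the harmonic measure of any domain of $\R^n$ satisfies
\begin{equation}\label{end}
\limsup_{t\to0}\frac{\omega(B(x,t))}{t^{d_n}}=\infty\qquad\text{for $\omega$-almost every }x,
\end{equation}
and it is carried by a set of zero $\mathcal H^{d_n}$-measure.}

\smallskip
\noindent This is the counterpart in higher dimensions of the theorem of \cite{W1}. Its conclusion is stronger, and it fails for $n=2$, as the disk shows.

\smallskip
The second question is which dimensions actually occur. Two cases of it are posed in \cite{ABG}. Challenge 4 there asks for a domain of $\R^3$ whose harmonic measure has an exactly computed dimension larger than $2$. Challenge 8 asks whether the maximal dimension drop
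\begin{equation}\label{mn}
m_n=\sup_{\Omega\subset\R^n}\left(\dim\partial\Omega-\ov\dim\,\omega\right)
\end{equation}
exceeds $n-d_n$, and asks for the value of $m_2$. We introduce the trapezoid
\begin{equation}\label{trap}
\mathcal T_n=\{(s,d):\ n-2\le d\le d_n,\ d\le s\le n\}
\end{equation}
and obtain a complete description, for all $n\ge2$.

\smallskip
\noindent{\it 2- The set of all pairs $(\dim\partial\Omega,\ov\dim\,\omega)$ is $\mathcal T_n$. Each $(s,d)\in\mathcal T_n$ is realized by the complement of a Cantor set whose harmonic measure has exact dimension $d$. If $s\geq n-1$, it is also realized by a bounded domain.

\smallskip
\noindent 3- The pairs given by strongly separated self-similar Cantor sets are dense in $\mathcal T_n$. In particular the supremum \eqref{dn} may be restricted to such sets.}

\smallskip
It follows that $m_n=2$, and that every number in $(2,d_3]$ is the exact dimension of a harmonic measure in $\R^3$. The inequality $d_n>n-1$ is used as a black box, so we give no numerical lower bound for the length of this interval. The equality $m_n=2$, taken alone, can also be derived from the unavoidable sets of dimension $n-2$ constructed by Hansen and Netuka \cite{HN}. Statement 3 is a fractal approximation principle in the spirit of those of Carleson and Jones \cite{CJ} and Makarov \cite{Ma2} for planar spectra. It shows that Wolff's phenomenon occurs for self-similar Cantor sets, in contrast with Carleson's planar theorem \cite{Ca}. It also shows that the dimension drop proved by Azzam \cite{Az} for Ahlfors regular boundaries of dimension $s>n-1$ can be arbitrarily small when $s\le d_n$.

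\smallskip
All these results come from a self-improvement property, proved in Section 3. {\it If $\omega(B(x,t))=o(t^d)$ on some set of positive harmonic measure, then there is another domain whose harmonic measure has an exact dimension strictly larger than $d$.} We surround a compact part $F$ of the set by an absorbing layer of small copies of $F$, and iterate. The layer makes $F$ invisible, as in the champagne domains of \cite{HN}. The paths which were to end on $F$ are stopped in the layer with an arbitrarily large gain of entropy. The difficulty is to keep the loss caused by the other paths bounded. For this we add some larger copies, selected by maximizing a penalized capacity. The idea of stopping the heavy part of harmonic measure by modifying the domain goes back to \cite{JW}, and the use of ergodic theory to \cite{Ca}. Section 4 contains the construction of the Cantor sets.

\section{Swept measures}

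In the sequel $B_t=B(0,t)$, $W$ is a Brownian motion, $T_Z$ is its hitting time of a closed set $Z$, and $T=T_{\partial B_4}$. We denote by $\PP$ the law of $W$ when $W_0$ is uniformly distributed on $\partial B_3$. The notation $a\asymp b$ means $C^{-1}b\le a\le Cb$. We use \cite{PS} for classical potential theory and \cite{Mat} for densities and Hausdorff measures.

\begin{definition}
If $K\subset\ov B_1$ is compact, we set
\[
\mu_K(A)=\PP(T_K<T,\ W_{T_K}\in A),\qquad \Cp K=\mu_K(K).
\]
\end{definition}

Let $G$ be the Green operator of $-\Delta$ in $B_4$. The potential of the uniform probability on $\partial B_3$ equals a constant $c_0$ in $B_3$. Hence $\mu_K$ is $c_0$ times the equilibrium measure of $K$ in $B_4$, and it charges no polar set. Moreover $\Cp K>0$ if and only if $K$ is non-polar, and $\Cp$ is continuous along decreasing sequences of compact sets. The function $u_K=c_0-G\mu_K$ is subharmonic in $B_3$ and satisfies
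\begin{equation}\label{uK}
0\le u_K\le c_0,\qquad \Delta u_K=\mu_K,\qquad u_K=0\ \text{ on $K$ outside a polar set}.
\end{equation}
If $K\subset K'$, then $u_{K'}\le u_K$ and $\mu_{K'}|_K\le\mu_K$.

\begin{lemma}\label{flux}
Let $x\in\ov B_1$ and $0<t\le1$.

\noindent(a) There holds $\mu_K(\ov B(x,t))\le Ct^{n-2}\sup_{B(x,2t)}u_K$.

\noindent(b) Let $d>n-2$. If $u_K(x)=0$ and $\mu_K(B(x,r))\le\delta r^d$ for all $r\le2t$, then $u_K\le C(n,d)\,\delta\, t^{d-n+2}$ in $B(x,t)$.
\end{lemma}

\Proof For (a), test $\Delta u_K=\mu_K$ with a cut-off function. For (b), Jensen's formula shows that the mean of $u_K$ on $\partial B(x,r)$ is a constant multiple of $\int_0^r\mu_K(B(x,\tau))\tau^{1-n}d\tau$. So the mean of $u_K$ on $B(x,2t)$ is at most $C\delta t^{d-n+2}$, and we conclude by subharmonicity. \qeda

We shall apply (a) to the set $K\cup Q$, where $Q=\ov B(x,t)\subset\ov B_1$. Since $u_{K\cup Q}\le u_K$, it gives
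\begin{equation}\label{hit}
\PP(T_Q\le T_K,\ T_Q<T)\le Ct^{n-2}\sup_{B(x,2t)}u_K .
\end{equation}

\begin{lemma}\label{loc}
Let $\phi(x)=x_0+rx$, let $S\subset\ov B_1$ be compact, and let $Z\supset\phi(S)$ be closed. Let $\omega$ be the hitting distribution of $Z$ for a Brownian motion started outside $\phi(B_4)$.

\noindent(a) If $A\subset S$ and $\mu_S(A)=0$, then $\omega(\phi(A))=0$.

\noindent(b) If $Z\cap\phi(\ov B_4)=\phi(S)$, there is $N\ge0$ such that $\omega(\phi(A))\asymp N\mu_S(A)$ for all Borel sets $A\subset S$, with constants depending only on $n$.
\end{lemma}

\Proof The function $h_A(y)=P_y(T_S<T,\,W_{T_S}\in A)$ is harmonic in $B_4\setminus\ov B_1$, and its mean on $\partial B_3$ is $\mu_S(A)$. By Harnack's inequality,
\begin{equation}\label{hA}
h_A\asymp\mu_S(A)\qquad\text{on }\partial B_3 .
\end{equation}
Let $\sigma_1<\sigma_2<\dots$ be the successive hitting times of $\phi(\partial B_3)$, separated by exits from $\phi(B_4)$. The strong Markov property gives
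\[
\omega(\phi(A))\le\sum_kE\left[h_A(\phi^{-1}(W_{\sigma_k}));\ \sigma_k<T_Z\right],
\]
with equality in case (b). This proves (a), and also (b) with $N=\sum_kP(\sigma_k<T_Z)$. This sum is finite unless $S$ is polar, in which case we take $N=0$. \qeda

In particular $\mu_K$ is comparable to the harmonic measure of the unbounded component of $\R^n\setminus K$. Taking $Z=K\cup\partial B_4$, we may also apply the lemma to $\omega=\mu_K$ whenever $\phi(\ov B_4)\subset B_1$.

\begin{lemma}\label{abs}
Let $S\subset\ov B_1$ be compact, $\ov B(x,4r)\subset B(y,R)$ and $R\le\Lambda r$. Then Brownian motion started from $y$ meets $x+rS$ before leaving $B(y,R)$ with probability at least $c(n,\Lambda)\Cp S$.
\end{lemma}

\Proof It reaches $\partial B(x,3r)$ before leaving $B(y,R)$ with probability at least $c(n,\Lambda)$. Then apply \eqref{hA} with $A=S$. \qeda

The next result is a version, for countably many maps, of the ergodic argument of \cite{Ca}.

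\begin{proposition}\label{erg}
Let $\phi_i(x)=x_i+r_ix$ be finitely or countably many maps such that the balls $\phi_i(\ov B_4)$ are disjoint and contained in $B_1$. Let $K\subset\ov B_1$ be a non-polar compact set such that $K\cap\phi_i(\ov B_4)=\phi_i(K)$ for every $i$. Put $p_i=\mu_K(\phi_i(K))/\Cp K$ and assume
\[
\sum_i p_i=1,\qquad \sum_i p_i\log(1/r_i)<\infty .
\]
Then $\mu_K$ has an exact dimension $D$. Moreover there is a probability vector $q_i\asymp p_i$ such that
\begin{equation}\label{ent}
D\sum_iq_i\log\frac1{r_i}\ge\sum_iq_i\log\frac1{p_i}-C .
\end{equation}
All the constants depend only on $n$.
\end{proposition}

\Proof Put $P=\mu_K/\Cp K$. For a word $w=i_1\dots i_k$ let $\phi_w=\phi_{i_1}\circ\dots\circ\phi_{i_k}$, and let $r_w$ be its ratio. By induction $K\cap\phi_w(\ov B_4)=\phi_w(K)$, so Lemma \ref{loc} yields
\begin{equation}\label{qb}
C^{-1}P(\phi_wK)P(A)\le P(\phi_wA)\le CP(\phi_wK)P(A)\qquad\forall A\subset K\text{ Borel}.
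\end{equation}
Thus almost every $x$ has an infinite address. Let $w_k(x)$ be its first $k$ letters, and define the shift $\tau$ by $\tau=\phi_i^{-1}$ on $\phi_i(K)$.

Summing \eqref{qb} over the words of length $k$ gives $C^{-1}P\le\tau^k_*P\le CP$. A weak* cluster point in $L^\infty(P)$ of the Ces\`aro means of the densities defines an invariant probability $\nu\asymp P$. If $A$ is invariant, then $P(A\cap\phi_wK)=P(\phi_wA)\ge C^{-1}P(A)P(\phi_wK)$ for all $w$. By martingale convergence $P(A)\in\{0,1\}$, so $\nu$ is ergodic. We set $q_i=\nu(\phi_iK)$.

By \eqref{qb}, the functions $f_k(x)=\log\big(CP(\phi_{w_k(x)}K)\big)$ satisfy $f_{k+m}\le f_k+f_m\circ\tau^k$. By the ergodic theorems of Kingman and Birkhoff there holds, almost everywhere,
\[
-\frac{f_k}k\to h\ge\sum_i q_i\log\frac1{p_i}-\log C,\qquad
\frac1k\log\frac1{r_{w_k}}\to\chi=\sum_i q_i\log\frac1{r_i}\in(0,\infty),
\]
where $h$ is a constant. Finally $K\cap B(x,3r_{w_k(x)})=\phi_{w_k(x)}(K)$, and $\log r_{w_{k+1}}/\log r_{w_k}\to1$. Hence both local dimensions equal $D=h/\chi$ almost everywhere, and this number is necessarily at most $n$. \qeda

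\section{The critical exponent}

\subsection{The absorbing layer}

Let $F\subset\ov B_{1/2}$ be a non-empty compact set and $\rho=\dist(\cdot,F)$. We fix a maximal family of points $x_i\in\{0<\rho\le1/4\}$ such that the balls $B(x_i,\rho_i/10)$ are disjoint, where $\rho_i=\rho(x_i)$. We put
\[
r_i=\rho_i/50,\qquad \phi_i(x)=x_i+r_ix,\qquad Q_i=\phi_i(\ov B_1).
\]
The balls $\phi_i(\ov B_4)$ are disjoint and contained in $B_1\setminus F$. For each $\epsilon>0$, only finitely many of them have $\rho_i>\epsilon$.

By maximality, if $0<\rho(x)\le1/4$ there is an index $i=i(x)$ with $|x-x_i|<(\rho(x)+\rho_i)/10$. We choose it measurably, with $i(x)=i$ on $Q_i$. Then
\begin{equation}\label{wh}
\tfrac9{11}\rho(x)\le\rho_{i(x)}\le\tfrac{11}9\rho(x),\qquad \phi_{i(x)}(\ov B_4)\subset B(x,\rho(x)/3).
\end{equation}

We cut a Brownian path into {\it steps}. Put $\tau_0=0$ and $\xi_k=W_{\tau_k}$, and let $\tau_{k+1}$ be the first exit time from $B(\xi_k,\rho(\xi_k)/2)$ after $\tau_k$. Every time smaller than $T_F$ belongs to some step $[\tau_k,\tau_{k+1})$. Given a set $I$ of indices, we call the $k$-th step {\it exposed} if $\rho(\xi_k)\le1/4$ and $i(\xi_k)\in I$.

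\begin{lemma}\label{steps}
Let $S\subset\ov B_1$ be a non-polar compact set, and let $Z$ be a closed set containing $\phi_i(S)$ for all $i\in I$. There is $\beta=\beta(n,S)\in(0,1)$ such that, for every $m$, the probability of completing $m$ exposed steps before $T_Z$ is at most $(1-\beta)^m$.
\end{lemma}

\Proof By \eqref{wh} and Lemma \ref{abs}, each exposed step meets $Z$ with conditional probability at least $\beta$, given the past. \qeda

From now on, in this section, we assume $n\ge3$. For a set $I$ of indices we consider the compact set
\[
K_I=F\cup\bigcup_{i\in I}\phi_i(F),
\]
and we write $u_I$ and $\mu_I$ for $u_{K_I}$ and $\mu_{K_I}$. For every index $i$ we put $y_i=\phi_i(3e_1)$ and $a_i(I)=u_I(y_i)$. By Harnack's inequality $u_I\asymp a_i(I)$ on $\phi_i(\partial B_3)$. By the maximum principle $u_I\le Ca_i(I)$ in $\phi_i(B_3)$.

\begin{lemma}\label{toggle}
Assume that $F$ is non-polar. The following estimates hold with constants depending only on $n$ and $F$.

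\noindent(a) If $|x'-x|\le\rho(x)/2$ and $\rho(x),\rho(x')\in(0,1/4]$, then $a_{i(x')}(I)\le Ca_{i(x)}(I)$.

\noindent(b) If $i\in I$, then $\mu_I(Q_i)\asymp r_i^{n-2}a_i(I)$.

\noindent(c) If $i\notin I$ and $I'=I\cup\{i\}$, then $a_i(I')\asymp a_i(I)$ and
\[
\Cp K_{I'}-\Cp K_I\asymp r_i^{n-2}a_i(I)^2 .
\]
\end{lemma}

\Proof (a) By \eqref{wh}, the polygonal line $y_{i(x)},x,x',y_{i(x')}$ has length at most $2\rho(x)$, and $\rho\asymp\rho(x)$ on it. Replace each of its parts inside a ball $\phi_j(\ov B_2)$ by a shortest arc of the boundary sphere. We get a curve of length at most $C\rho(x)$ whose distance to $K_I$ is at least $c\rho(x)$. Harnack's inequality applies along it.

(b) The upper bound is Lemma \ref{flux}(a). Let $G'$ be the Green operator of $\phi_i(B_3)$. In this ball $u_I\ge ca_i(I)-G'(\mu_I|_{Q_i})$. Let $\nu$ be the equilibrium measure of $\phi_i(F)$ in the same ball. Its mass is a constant multiple of $r_i^{n-2}$, and $G'\nu\le1$. By \eqref{uK},
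\[
0=\int u_I\,d\nu\ge c\,r_i^{n-2}a_i(I)-\mu_I(Q_i).
\]

(c) Since $\mu_{I'}|_{K_I}\le\mu_I$, we have $0\le u_I-u_{I'}\le G(\mu_{I'}|_{Q_i})$. As $n\ge3$, the right-hand side at $y_i$ is at most $Cr_i^{2-n}\mu_{I'}(Q_i)\le Ca_i(I')$. This proves $a_i(I')\asymp a_i(I)$. By \eqref{uK} and the symmetry of $G$,
\[
\int_{Q_i}u_I\,d\mu_{I'}=\int u_I\,d\mu_{I'}=c_0\Cp K_{I'}-\int G\mu_{I'}\,d\mu_I=c_0\left(\Cp K_{I'}-\Cp K_I\right).
\]
The function $u_I$ is harmonic in $\phi_i(B_4)$, so $u_I\asymp a_i(I)$ on $Q_i$. We conclude by applying (b) to $I'$. \qeda

\subsection{The self-improvement}

We first pass from an arbitrary domain to a compact set.

\begin{lemma}\label{red}
Let $\omega$ be the harmonic measure of a domain $\Omega$, and $E$ a Borel set with $\omega(E)>0$. After a translation and a dilation, there are a compact set $K_0\subset\ov B_{1/2}$ and a Borel set $E'\subset E\cap K_0$ such that $\mu_{K_0}(E')>0$ and, for all $x\in E'$,
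\[
u_{K_0}(x)=0,\qquad 0<\lim_{t\to0}\frac{\omega(B(x,t))}{\mu_{K_0}(B(x,t))}<\infty .
\]
\end{lemma}

\Proof We may assume that $\omega(E\cap B_{1/2})>0$ and that the pole lies outside $B_4$. Take $K_0=\partial\Omega\cap\ov B_{1/2}$. By Lemma \ref{loc}(a), $\omega|_{K_0}\ll\mu_{K_0}$. By \eqref{uK} and the differentiation theorem for Radon measures, both properties hold at $\omega$-almost every point of $B_{1/2}$. \qeda

\begin{theorem}\label{imp}
Let $n\ge3$ and $d>n-2$. Assume that the harmonic measure of some domain of $\R^n$ satisfies $\omega(B(x,t))=o(t^d)$ as $t\to0$, for all $x$ in a set of positive $\omega$-measure. Then there is a non-polar compact set $K\subset\ov B_1$ such that $\mu_K$ has an exact dimension $D>d$. In particular $d<d_n$.
\end{theorem}

\Proof Put $\gamma=d-n+2$. By Lemma \ref{red} and Egorov's theorem, there are compact sets $F\subset K_0\subset\ov B_{1/2}$ and a bounded, positive, nondecreasing function $\delta(t)$ with $\delta(0^+)=0$, such that $b:=\mu_{K_0}(F)>0$ and
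\[
u_{K_0}(z)=0,\qquad \mu_{K_0}(B(z,t))\le\delta(t)t^d\qquad\forall z\in F,\ \forall t>0 .
\]
We use the balls $Q_i$ associated with $F$. The ball $\phi_i(B_2)$ is contained in $B(z,2\rho_i)$ for some $z\in F$. Hence Lemma \ref{flux}(b) and \eqref{hit} give
\begin{equation}\label{inter}
\PP(T_{Q_i}\le T_{K_0},\ T_{Q_i}<T)\le C\delta(4\rho_i)\,r_i^d .
\end{equation}
Let $M\ge1$ and $\epsilon\in(0,1/4)$ be parameters. The constants below may depend on $n$, $d$, $K_0$, $F$ and $\sup\delta$, but not on $M$ or $\epsilon$.

\smallskip
\noindent{\it Step 1: selection of the balls.} Let $I_\epsilon=\{i:\rho_i\le\epsilon\}$. Among the finitely many sets $J$ of indices which are disjoint from $I_\epsilon$, choose one which maximizes
\[
\Cp K_{I_\epsilon\cup J}-M^2\sum_{j\in J}r_j^{n-2+2\gamma}.
\]
Put $I=I_\epsilon\cup J$ and $a_i=a_i(I)$. Neither adding an index to $J$ nor removing one increases this quantity. Therefore, by Lemma \ref{toggle}(c),
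\begin{equation}\label{sel}
a_i\le CMr_i^\gamma\quad\text{if }i\notin I,\qquad\qquad a_j\ge cMr_j^\gamma\quad\text{if }j\in J .
\end{equation}
By Lemma \ref{toggle}(b), $\mu_I(Q_j)\ge cMr_j^d$ for $j\in J$. Hence
\begin{equation}\label{sumJ}
\sum_{j\in J}r_j^d\le C/M .
\end{equation}

Let $K$ be the closure of the union of the sets $\phi_w(F)$, where $w$ runs over all words in the alphabet $I$, including the empty one. Then
\[
K=F\cup\bigcup_{i\in I}\phi_i(K)\supset K_I .
\]
For $i\in I$ we put $m_i=\mu_K(Q_i)$. Since $u_K\le u_I$, Lemma \ref{flux}(a) gives
\begin{equation}\label{mi}
m_i\le Cr_i^{n-2}a_i .
\end{equation}

\smallskip
\noindent{\it Step 2: the set $F$ is invisible.} We apply Lemma \ref{steps} with $S=F$ and $Z=K$. By \eqref{wh}, a step is exposed whenever $\rho(\xi_k)\le\epsilon/2$. During one step $\rho$ is divided by at most $2$. So a path which first hits $K$ at a point where $\rho\le2^{-m-2}\epsilon$ has completed at least $m$ exposed steps. Consequently $\mu_K(\{\rho\le2^{-m-2}\epsilon\})\le(1-\beta)^m$, and
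\begin{equation}\label{inv}
\mu_K(F)=0,\qquad\sum_{i\in I}m_i\log(1/r_i)<\infty .
\end{equation}
Thus Proposition \ref{erg} applies to $K$.

\smallskip
\noindent{\it Step 3: the loss is bounded.} Put $\theta_i=\max\{1,a_ir_i^{-\gamma}\}$. Define $\Theta(x)=\theta_{i(x)}$ if $0<\rho(x)\le1/4$, and $\Theta(x)=1$ if $\rho(x)>1/4$. By Lemma \ref{toggle}(a), \eqref{wh} and the bound $a_i\le c_0$, there is $C_1\ge2$ such that
\[
\Theta(x')\le C_1\Theta(x)\qquad\text{whenever }|x'-x|\le\rho(x)/2 .
\]
By \eqref{sel}, there is $C_2\ge1$ such that a step is exposed whenever $\Theta(\xi_k)>C_2M$. Moreover $\Theta(\xi_0)=1$.

Suppose that the path first hits $K$ in a ball $Q_i$ with $\theta_i>C_1^{m+1}C_2M$. Then the $m$ steps preceding the one in which this happens exist, and all of them are exposed. By Lemma \ref{steps},
\[
\sum\left\{m_i:\ \theta_i>C_1^{m+1}C_2M\right\}\le(1-\beta)^m .
\]
Since $m_i\le C\theta_ir_i^d$ by \eqref{mi}, we obtain
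\begin{equation}\label{loss}
\sum_{i\in I}m_i\log^+\frac{m_i}{r_i^d}\le C+\log M .
\end{equation}

\smallskip
\noindent{\it Step 4: the gain is large.} Write $\delta=\delta(4\epsilon)$ and $H=\{i\in I_\epsilon:\ m_i>\sqrt\delta\,r_i^d\}$. Then $\sum_{i\in H}r_i^d\le\delta^{-1/2}$. Consider the event
\[
T_{K_0}<T,\qquad W_{T_{K_0}}\in F,\qquad T_{Q_i}>T_{K_0}\quad\forall i\in J\cup H .
\]
By \eqref{inter} and \eqref{sumJ}, its probability is at least $b-C/M-C\sqrt\delta$. We now fix $M$ so that $C/M\le b/4$. For all small $\epsilon$, the probability is then at least $b/2$, and $\delta<1$.

On this event $T_K\le T_{K_0}$, because $F\subset K$. By \eqref{inv}, the point $W_{T_K}$ then belongs almost surely to some $Q_i$ with $i\in I_\epsilon\setminus H$. Therefore
\begin{equation}\label{gain}
\sum_{i\in I}m_i\log^+\frac{r_i^d}{m_i}\ge\frac b4\log\frac1\delta .
\end{equation}

\smallskip
\noindent{\it Step 5: conclusion.} Since $\Cp F\le\Cp K\le1$, the vectors of Proposition \ref{erg} satisfy $q_i\asymp p_i\asymp m_i$. Combining \eqref{ent}, \eqref{loss} and \eqref{gain}, we get
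\[
(D-d)\sum_iq_i\log\frac1{r_i}\ \ge\ \sum_iq_i\log\frac{r_i^d}{p_i}-C\ \ge\ c\log\frac1{\delta(4\epsilon)}-C(1+\log M).
\]
The right-hand side is positive if $\epsilon$ is small, so that $D>d$. Finally $D\le d_n$, because $\mu_K$ is comparable to a harmonic measure. \qeda

\begin{corollary}\label{seed}
For every $n\ge2$ and $\tau>0$ there is a non-polar compact set $K\subset\ov B_1$ such that $\mu_K$ has an exact dimension in $(d_n-\tau,d_n]$.
\end{corollary}

\Proof If $n=2$, then $d_2=1$ by \cite{JW}, and we take a disk. Let $n\ge3$ and $\max\{n-2,d_n-\tau\}<d<d_n$. The number $\ov\dim\,\omega$ is the essential supremum of the lower local dimension of $\omega$. So some harmonic measure has lower local dimension larger than $d$ on a set of positive measure, and Theorem \ref{imp} applies. \qeda

\subsection{The endpoint}

For a Radon measure $\mu$ we put $\theta^{d}(\mu,x)=\limsup_{t\to0}t^{-d}\mu(B(x,t))$. The next lemma uses a blow-up and a touching ball; compare \cite{Az}.

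\begin{lemma}\label{touch}
If $d>n-1$ and $\omega$ is a harmonic measure in $\R^n$, then $\theta^d(\omega,x)\in\{0,\infty\}$ for $\omega$-almost every $x$.
\end{lemma}

\Proof Assume the contrary, and put $\gamma=d-n+2>1$. By Lemma \ref{red} there are compact sets $F\subset K_0$ and a constant $M$ such that, with $\mu=\mu_{K_0}$ and $u=u_{K_0}$, there holds $\mu(F)>0$ and
\[
u(z)=0,\qquad\theta^d(\mu,z)>0,\qquad\mu(B(z,t))\le Mt^d\qquad\forall z\in F,\ \forall t>0 .
\]
Let $x\in F$ be a point of $\mu$-density of $F$, and choose $t_k\to0$ with $\mu(B(x,t_k))\ge ct_k^d$. Put
\[
v_k(y)=t_k^{-\gamma}u(x+t_ky),\qquad F_k=(F-x)/t_k .
\]
By Lemma \ref{flux}(b), $0\le v_k(y)\le C|y-z|^\gamma$ whenever $z\in F_k$ and $|y-z|<1/t_k$. A subsequence converges in $L^1_{loc}(\R^n)$ to a subharmonic function $v\ge0$. The measures $\Delta v_k$ converge weakly to $\lambda=\Delta v$, and $\lambda(\ov B_1)\ge c$.

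By the choice of $x$, $\Delta v_k(B_R\setminus F_k)\to0$ for every $R$. Hence each point of $\supp\lambda$ is a limit of points of $F_k$. It follows that
\[
v\le C\dist(\cdot,\supp\lambda)^\gamma
\]
almost everywhere, and then everywhere by subharmonicity. Take $y$ with $v(y)>0$, and put $R=\dist(y,\supp\lambda)>0$. The function $v$ is positive and harmonic in $B(y,R)$, so $v(y')\ge c(R-|y'-y|)$ there by Harnack's inequality. Letting $y'$ tend radially to a point of $\supp\lambda\cap\partial B(y,R)$, we contradict $\gamma>1$. \qeda

\begin{theorem}\label{endpoint}
If $n\ge3$, the harmonic measure of any domain of $\R^n$ satisfies \eqref{end}. It is carried by a set of zero $\mathcal H^{d_n}$-measure.
\end{theorem}

\Proof By Theorem \ref{imp} with $d=d_n$, there holds $\theta^{d_n}(\omega,\cdot)>0$ almost everywhere. Since $d_n>n-1$ by \cite{W2}, Lemma \ref{touch} gives \eqref{end}. For every $\Lambda>0$, the set where $\theta^{d_n}(\omega,\cdot)>\Lambda$ has $\mathcal H^{d_n}$-measure at most $C/\Lambda$, by \cite[Theorem 6.9]{Mat}. So the set where the density is infinite is $\mathcal H^{d_n}$-null. \qeda

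\section{The Cantor construction}

\subsection{Patterns}

In this section $n\ge2$. We put $B^*=\ov B_{1/4}$ and $\kappa=\frac13\Cp B^*$. We first observe that a thick enough piece of lattice acts as a screen.

\begin{lemma}\label{screen}
For $\tau,\kappa'>0$ there is $A_0=A_0(n,\tau,\kappa')$ with the following property. Let $A\ge A_0$, and let $Y$ and $S\subset\ov B_1$ be compact sets with $\Cp S\ge\kappa'$. Let $Z$ be a closed set which contains $x+rS$ for all $x\in10r\Z^n$ such that $\dist(x,Y)\le Ar$. Then Brownian motion started at distance larger than $Ar$ from $Y$ satisfies
\[
P(T_Y<\infty,\ T_Y\le T_Z)\le\tau .
\]
\end{lemma}

\Proof Put $\ell=5\sqrt n+5$, and let $A\ge(2m+1)\ell$. Before it reaches $Y$, the path passes through the levels $\dist(\cdot,Y)=2j\ell r$, for $j=m,\dots,1$. When it first reaches one of them, at a point $y$, there is a lattice point $x$ with $\ov B(x,4r)\subset B(y,\ell r)$ and $\dist(x,Y)\le Ar$. By Lemma \ref{abs}, the path meets $Z$ before leaving $B(y,\ell r)$ with conditional probability at least $c\kappa'$. It leaves this ball before reaching the next level or $Y$. It suffices to take $m$ such that $(1-c\kappa')^m\le\tau$. \qeda

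\begin{definition}\label{pat}
A {\bf pattern} is a pair $(X,r)$, where $X$ is a finite set with at least two points and the balls $\ov B(x,4r)$, $x\in X$, are disjoint and contained in $B_1$. Put $L=\log(1/r)$. The pattern has {\bf type} $(s,d)$ with {\bf error} $\eta\in(0,1)$ if
\[
\eta L\ge1,\qquad|\log\#X-sL|\le\eta L,
\]
and if, for every compact $S\subset\ov B_1$ with $\Cp S\ge\kappa$, the set $K=X+rS$ and the numbers $p_x=\mu_K(x+rS)/\Cp K$ satisfy
\begin{equation}\label{type}
\Cp K\ge\kappa,\qquad\sum_{x\in X}p_x\,(\log p_x+dL)^2\le\eta^2L^2 .
\end{equation}
\end{definition}

\begin{proposition}\label{exist}
Let $d=n-2$ or $d=d_n$, and let $d\le s\le n$. There are patterns of type $(s,d)$ with arbitrarily small error.
\end{proposition}

\Proof Let $0<\tau<\kappa/2$.

\smallskip
\noindent{\it Step 1: a model with a screened ball.} There is a non-polar compact set $S_0\subset\ov B_1$ such that both local dimensions of $\mu_{S_0}$ lie in $(d-\tau,d+\tau)$ almost everywhere. For $d=d_n$ this is Corollary \ref{seed}. For $d=n-2$, take a self-similar Cantor set of dimension in $(n-2,n-2+\tau)$, which is non-polar by Frostman's theorem. The lower local dimension is at least $n-2$ by Lemma \ref{flux}(a). The upper one is, almost everywhere, at most the box dimension of $S_0$.

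Put $K_0=(10\sigma\Z^n\cap B_{2/5})+\sigma S_0$. If $\sigma$ is small, then $K_0\subset B_{1/2}$, and Lemma \ref{screen} with $A=1/(10\sigma)$ gives $\PP(T_{B^*}<\infty,\,T_{B^*}\le T_{K_0})\le\tau$. Hence
\begin{equation}\label{caps}
\Cp K_0\ge3\kappa-\tau,\qquad\Cp(K_0\cup B^*)\le\Cp K_0+\tau .
\end{equation}
By Lemma \ref{loc}(b), the local dimensions of $\mu_{K_0}$ also lie in $(d-\tau,d+\tau)$ almost everywhere. So there are $t_0>0$ and a compact set $F\subset K_0$ such that $\mu_{K_0}(K_0\setminus F)\le\tau$, $u_{K_0}=0$ on $F$, and
\begin{equation}\label{two}
t^{d+\tau}\le\mu_{K_0}(B(z,t))\le t^{d-\tau}\qquad\forall z\in F,\ \forall t\le t_0 .
\end{equation}
Moreover, for $z\in F$ and $t$ small,
\begin{equation}\label{usmall}
u_{K_0}\le Ct^{d-\tau-n+2}\qquad\text{in }B(z,t).
\end{equation}
This follows from Lemma \ref{flux}(b) if $d=d_n$, and from $u_{K_0}\le c_0$ if $d=n-2$.

\smallskip
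\noindent{\it Step 2: the pattern.} Fix $A\ge\max\{A_0(n,\tau,\kappa),20n\}$. In what follows $r$ is small, and neither the constants nor the required smallness of $r$ depend on $S$. Put
\[
X'=\{x\in10r\Z^n:\ \dist(x,F)\le Ar\}.
\]
By the lower bound in \eqref{two}, $\#X'\le Cr^{-d-\tau}$. Let $X''$ be any set of $\lceil r^{-s+\tau}\rceil$ points of $10r\Z^n\cap B_{1/5}$, and put $X=X'\cup X''$. Then $(X,r)$ is a pattern, and $r^{-s+\tau}\le\#X\le r^{-s-2\tau}$.

Let $\Cp S\ge\kappa$ and $K=X+rS$. This set is contained in the union of $B^*$ and of the closed $(A+1)r$-neighbourhood of $K_0$. By \eqref{caps} and the continuity of the capacity, $\Cp K\le\Cp K_0+2\tau$. Consider the event
\[
\mathcal G=\{T_K<T_{K_0}<\min(T,T_{B^*}),\ W_{T_{K_0}}\in F\}.
\]
By Step 1 and by Lemma \ref{screen} with $Y=F$, there holds $\PP(\mathcal G)\ge\Cp K_0-3\tau$. Consequently
\begin{equation}\label{G}
\Cp K\ge3\kappa-4\tau\ge\kappa,\qquad\PP(\{T_K<T\}\setminus\mathcal G)\le5\tau .
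\end{equation}

\smallskip
\noindent{\it Step 3: distribution of the mass.} On $\mathcal G$, the point $W_{T_K}$ belongs to $x+rS$ for some $x\in X'$. By \eqref{hit} and \eqref{usmall}, for each $x\in X'$,
\[
\PP(\mathcal G,\ W_{T_K}\in x+rS)\le Cr^{d-\tau}.
\]
At most $r^{2\tau-d}$ points satisfy $p_x>r^{d-2\tau}$, so together they receive a part of $\mathcal G$ of probability at most $Cr^\tau$. The points of $X'$ with $p_x<r^{d+2\tau}$ have total mass at most $Cr^\tau$ as well. With \eqref{G}, we obtain
\[
\sum\{p_x:\ |\log p_x+dL|>2\tau L\}\le6\tau/\kappa .
\]
If $p_x\ge r^{n+1}$, then $|\log p_x+dL|\le(n+1)L$. Since $\#X\le r^{-n}$, the terms with $p_x<r^{n+1}$ contribute at most $r(n+1)^2L^2$ to the sum in \eqref{type}. This sum is therefore at most
\[
\left(4\tau^2+(n+1)^2(6\tau/\kappa+r)\right)L^2 .
\]
Given $\eta$, we conclude by choosing first $\tau$ and then $r$ small enough. \qeda

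\subsection{The range of the dimension}

To a sequence of patterns $(X_k,r_k)$ we associate the Cantor set
\begin{equation}\label{cantor}
K=\Big\{\sum_{k\ge1}r_1\cdots r_{k-1}\,x_k:\ x_k\in X_k\Big\}.
\end{equation}
Its complement is connected, being an increasing union of complements of finitely many disjoint closed balls. We write $L_k=\log(1/r_k)$ and $\Lambda_k=L_1+\dots+L_k$.

\begin{proposition}\label{moran}
Assume that $(X_k,r_k)$ has type $(s_k,e_k)$ with error $\eta_k$, that $L_k=O(k^{1/4})$, and that
\[
\frac1{\Lambda_k}\sum_{j\le k}(s_j,e_j,\eta_j)L_j\longrightarrow(s,d,\eta)\qquad\text{as }k\to\infty .
\]
Then $K$ is non-polar and $|\dim K-s|\le\eta$. Both local dimensions of $\mu_K$ lie within $C(n)\eta$ of $d$ almost everywhere.
\end{proposition}

\Proof Let $K_k$ be the set built from the patterns of index at least $k$, so that $K_k=X_k+r_kK_{k+1}$. It is the decreasing intersection of the sets
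\[
X_k+r_k\big(X_{k+1}+\dots+r_{m-1}(X_m+r_m\ov B_1)\big),\qquad m>k.
\]
Their capacities are at least $\kappa$, by induction from \eqref{type}. Hence $\Cp K_k\ge\kappa$, and the numbers
\[
p^{(k)}_x=\mu_{K_k}(x+r_kK_{k+1})/\Cp K_k
\]
satisfy \eqref{type}.

Let $y\in K$ have digits $x_1,x_2,\dots$ The set of points of $K$ with the same first $k$ digits is $K\cap B(y,3e^{-\Lambda_k})$. As $\Lambda_k\ge k$, we have $\Lambda_{k+1}/\Lambda_k\to1$, so local dimensions can be computed along these balls. The probability measure with independent uniform digits has, at every point of $K$, local dimensions within $\eta$ of $s$. This gives $|\dim K-s|\le\eta$.

Now let $y$ be distributed according to $P=\mu_K/\Cp K$. By Lemma \ref{loc}(b), the conditional probability of $x_k=x$, given the previous digits, is comparable to $p_x^{(k)}$. Therefore
\begin{equation}\label{prod}
\Big|\log P\big(B(y,3e^{-\Lambda_k})\big)-\sum_{j\le k}\log p^{(j)}_{x_j}\Big|\le Ck\le C\sum_{j\le k}\eta_jL_j .
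\end{equation}
For the same reason, $Y_k=|\log p^{(k)}_{x_k}+e_kL_k|$ satisfies
\[
E[Y_k^2\mid x_1,\dots,x_{k-1}]\le C\eta_k^2L_k^2 .
\]
Since $\sum L_k^2/\Lambda_k^2<\infty$, the martingale convergence theorem and Kronecker's lemma give, almost surely,
\[
\sum_{j\le k}Y_j\le C\sum_{j\le k}\eta_jL_j+o(\Lambda_k).
\]
Together with \eqref{prod}, this proves the claim. \qeda

\begin{theorem}\label{range}
Let $n\ge2$.

\noindent(i) Every domain of $\R^n$ with non-polar boundary satisfies $(\dim\partial\Omega,\ov\dim\,\omega)\in\mathcal T_n$.

\noindent(ii) For every $(s,d)\in\mathcal T_n$ there is a Cantor set $K$ with $\dim K=s$ such that the harmonic measure of $\R^n\setminus K$ has exact dimension $d$.

\noindent(iii) If moreover $s\ge n-1$, there is a bounded domain with $\dim\partial\Omega=s$ whose harmonic measure has exact dimension $d$.

\noindent(iv) For every $(s,d)\in\mathcal T_n$ and $\epsilon>0$ there is a pattern $(X,r)$ with the following property. The self-similar set $K=X+rK$ satisfies $|\dim K-s|<\epsilon$, and its harmonic measure has an exact dimension within $\epsilon$ of $d$.
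\end{theorem}

\Proof (i) Sets of dimension less than $n-2$ are polar, and $\omega$ charges no polar set. The other inequalities follow from the definitions.

(ii) We can write
\[
(s,d)=(1-\lambda)(s^0,n-2)+\lambda(s^1,d_n),\qquad\lambda\in[0,1],\ s^0\in[n-2,n],\ s^1\in[d_n,n].
\]
For each $m\ge2$, Proposition \ref{exist} provides a pattern $\mathcal P^0_m$ of type $(s^0,n-2)$ and a pattern $\mathcal P^1_m$ of type $(s^1,d_n)$, both with error $1/m$. At stage $k$ we use one of $\mathcal P^0_{m(k)}$ and $\mathcal P^1_{m(k)}$, where $m(k)\to\infty$ so slowly that $L_k=O(k^{1/4})$ in either case.

Let $\Lambda'_k$ be the sum of those $L_j$, $j\le k$, for which the second pattern was used. We use the second pattern at stage $k$ if and only if $\Lambda'_{k-1}\le\lambda\Lambda_{k-1}$. Then
\[
|\Lambda'_k-\lambda\Lambda_k|\le\max_{j\le k}L_j=o(\Lambda_k),
\]
and Proposition \ref{moran} applies with $\eta=0$.

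(iii) Let $K$ be given by (ii). Take the maps $\phi_i$ of Section 3.1 associated with $F=\partial B_{1/2}$, and let $I=\{i:x_i\in B_{1/2}\}$. The set
\[
\Omega=B_{1/2}\setminus\bigcup_{i\in I}\phi_i(K)
\]
is a domain which contains $0$, and $\dim\partial\Omega=\max\{s,n-1\}=s$. A path from $0$ to $F$ makes infinitely many exposed steps, so $\omega(F)=0$ by Lemma \ref{steps}. By Lemma \ref{loc}(b), on each $\phi_i(K)$ the measure $\omega$ is comparable to a multiple of the image of $\mu_K$. Hence it has exact dimension $d$.

(iv) Fix $m$ large. Repeat periodically a block made of $a$ copies of $\mathcal P_m^0$ and $b$ copies of $\mathcal P_m^1$. The integers $a$ and $b$ can be chosen so that $\lim\Lambda'_k/\Lambda_k$ is as close to $\lambda$ as we wish. The set \eqref{cantor} is self-similar for the pattern obtained by composing the block. Its harmonic measure has an exact dimension by Proposition \ref{erg}. Proposition \ref{moran}, with $\eta=1/m$, gives the two estimates. \qeda

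\begin{corollary}
For every $n\ge2$ there holds $m_n=2$, and this value is attained by a bounded domain. In particular $m_n>n-d_n$. Furthermore $d_n$ is the exact dimension of a harmonic measure, and it is the supremum of the dimensions of the harmonic measures of strongly separated self-similar Cantor sets.
\end{corollary}

\Proof On $\mathcal T_n$ the maximum of $s-d$ is $2$, and it is reached at $(n,n-2)$. On the other hand $n-d_n\le1$. The last two assertions are Theorem \ref{range}(ii) and (iv) with $d=d_n$. \qeda

\Remark The sets of Theorem \ref{range}(iv) are Ahlfors regular. Taking $s=d\in(n-1,d_n]$ shows that the drop in Azzam's theorem \cite{Az} can be arbitrarily small. Taking $(s,d)=(n,n-2)$ shows that it can be arbitrarily close to $2$. By Theorem \ref{endpoint}, when $n\geq3$, the harmonic measure of the extremal set with $s=d=d_n$ is singular with respect to $\mathcal H^{d_n}$, although there is no dimension drop.

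\end{document}
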